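\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pe}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\eop}{\hfill\vrule height5pt width5pt\medskip}

\title{The interface between two annihilating super-Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract.} Two populations of critical branching random walks on $\Z^d$, $d=2$ or $3$, annihilate each other on contact. We prove that this system has a scaling limit which does not depend on the walk, and which is also the limit of the Evans--Perkins competing species model as the killing rate tends to infinity. The limit is the unique pair of super-Brownian motions with a common killing measure and no collision local time. Its space-time interface has parabolic Hausdorff dimension $2$.

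\medskip
\noindent{\footnotesize AMS {\it subject classifications}. Primary 60J68, 60K35. Secondary 28A78, 60G57, 60J80.}

\section{Introduction}\label{intro}

Throughout, $d=2$ or $3$. Let $M_F$ be the space of finite measures on $\R^d$ with the weak topology. We write $\mu(f)=\int f\,d\mu$, $\|\cdot\|$ for the total variation norm, and $p_t$, $P_t$ for the Brownian density and semigroup. Let $\cM\subset M_F^2$ be the set of mutually singular pairs $(X,Y)$, with the induced topology. Such a pair is identified with the signed measure $u=X-Y$.

We study two super-Brownian populations which lose mass only by killing each other.

\begin{definition}\label{def}
An {\em annihilating pair} consists of adapted cadlag $M_F$-valued processes $X,Y$ with non-random initial values, and a random measure $K$ on $(0,\infty)\times\R^d$ with $K_t=K((0,t]\times\cdot)$ adapted and finite, such that for $f\in C_b^2$,
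\begin{equation}\label{MP}
\begin{aligned}
X_t(f)&=X_0(f)+\int_0^tX_s(\Delta f/2)\,ds+M^X_t(f)-K_t(f),\\
Y_t(f)&=Y_0(f)+\int_0^tY_s(\Delta f/2)\,ds+M^Y_t(f)-K_t(f).
\end{aligned}
\end{equation}
Here $M^X(f)$ and $M^Y(g)$ are orthogonal continuous local martingales with quadratic variations $\int_0^tX_s(f^2)ds$ and $\int_0^tY_s(g^2)ds$. The pair is {\em segregated} if for all $0<\delta<T$,
\begin{equation}\label{seg}
\Lambda(\delta,T):=\liminf_{\ve\downarrow0}\E\int_\delta^T\!\!\iint p_\ve(x-y)X_t(dx)Y_t(dy)\,dt=0.
\end{equation}
\end{definition}

Condition \eqref{seg} says that the collision local time $L(X,Y)$ of Barlow, Evans and Perkins \cite{BEP} vanishes. No formula for $K$ is prescribed. It is whatever killing keeps the two species apart. The {\em interface} of the pair is the space-time set
\[
\cI=\text{Supp}\bigl(dt\,X_t(dx)\bigr)\cap\text{Supp}\bigl(dt\,Y_t(dx)\bigr)\cap\bigl((0,\infty)\times\R^d\bigr).
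\]

Our starting point is the work of Mytnik and Perkins \cite{MP} on the boundary $F$ of the region visited by one super-Brownian motion. They found that $F$ has dimension $4-2\sqrt2$ if $d=2$, and $(9-\sqrt{17})/2$ if $d=3$ (see also \cite{HMP}). One of their motivations was the hope that $F$ might describe the border between two competing species at large scales. To study such a border directly one needs a continuum model in which two species exclude each other.

The established model of competition is that of Evans and Perkins \cite{EP}, which is \eqref{MP} with $K=\lambda L(X,Y)$. There the species interpenetrate. Moreover the natural scaling
\begin{equation}\label{scaling}
X^R_t(\cdot)=R^{-2}X_{R^2t}(R\,\cdot),\qquad\text{and likewise for $Y$ and $K$,}
\end{equation}
changes $\lambda$ into $\lambda R^{4-d}$. So for every fixed $\lambda>0$, the large scale behaviour is governed by the case $\lambda=\infty$. As far as we know this case has not been constructed. We construct it, characterize it, and show that it is the scaling limit of the simplest lattice model of competition.

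\begin{theorem}\label{unique}
For every $(X_0,Y_0)\in\cM$ there is a segregated annihilating pair starting at $(X_0,Y_0)$, and the law of $(X,Y,K)$ is unique. For each $t$, $(X_t,Y_t)\in\cM$ a.s. The process $(X,Y)$ is Markov, and this family of laws is covariant under the isometries of $\R^d$ and the scalings \eqref{scaling}.
\end{theorem}

To define the lattice model, fix a symmetric $q:\Z^d\to[0,\infty)$ whose support is finite and generates $\Z^d$, with $\sum_zq(z)z_iz_j=\delta_{ij}$. For $n\ge1$, particles of two types and of mass $n^{-2}$ live on $n^{-1}\Z^d$. Each particle jumps by $z/n$ at rate $n^2q(z)$, dies at rate $n^2/2$, and splits in two at rate $n^2/2$. When a particle lands on a site occupied by the other type, it is removed at once, together with one particle of that type. Let $X^n_t,Y^n_t$ be the two mass distributions, and let $K^n$ put mass $n^{-2}$ at the time and place of each annihilation. We call this the {\em lattice system}.

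\begin{theorem}\label{conv}
Let $(X,Y,K)$ be the segregated pair starting at $(X_0,Y_0)\in\cM$. Let $(X^n,Y^n,K^n)$ be either

\noindent(a) the lattice system, or

\noindent(b) a solution of the Evans--Perkins problem with rate $\lambda_n\to\infty$.

\noindent If $(X^n_0,Y^n_0)\to(X_0,Y_0)$, then
\begin{equation}\label{weakconv}
(X^n_\cdot+K^n_\cdot,\ Y^n_\cdot+K^n_\cdot,\ K^n)\Longrightarrow(X_\cdot+K_\cdot,\ Y_\cdot+K_\cdot,\ K)
\end{equation}
in $D(\R_+,M_F)^2\times M_F(\R_+\times\R^d)$, and the finite-dimensional distributions of $(X^n,Y^n)$ converge to those of $(X,Y)$.
\end{theorem}

In particular the limit in (a) is rotationally covariant and independent of $q$. Next, let $\dim$ and $\mathcal H^2$ denote Hausdorff dimension and measure for the parabolic metric $|t-s|^{1/2}+|x-y|$.

\begin{theorem}\label{dimthm}
Let $(X,Y,K)$ be a segregated pair.

\noindent(a) With probability one, $\mathcal H^2(\cI)<\infty$, and $\{x:(t,x)\in\cI\}$ is finite for Lebesgue a.e.\ $t$.

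\noindent(b) With probability one, $K$ is supported by $\cI$ and charges no Borel set of dimension less than $2$. Hence
\[
\dim(\cI)=2\quad\text{a.s.\ on }\{K\ne0\}.
\]
This event has positive probability whenever $X_0\neq0$ and $Y_0\ne0$.
\end{theorem}

\begin{remark}\rm
(a) The projection of $\cI$ on $\R^d$ is the set of all places where the species ever meet. By Theorem~\ref{dimthm} it has dimension at most $2$. For $d=3$ this is smaller than $\dim(F)\approx2.44$, so the border between two species which act on each other is not described by $F$.

(b) The segregation condition cannot be dropped. The difference $u=X-Y$ solves the same signed martingale problem for the independent pair and for every value of $\lambda$. In one dimension the analogous equation, $\partial_tu=\frac12u''+|u|^{1/2}\dot W$, is not well posed \cite{MMP}.

(c) Our proof uses that the two species have the same diffusivity and branching rate. We allow $t\mapsto K_t$ to jump. We show that it has no jump at a fixed time, but we do not prove that it is continuous.
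\end{remark}

For finite $\lambda$, existence was proved in \cite{EP} and uniqueness by Mytnik \cite{My}, using duality. Durrett, Mytnik and Perkins \cite{DMP} derived finite rate models from particle systems whose interaction is weakened as the mesh goes to zero. In Theorem~\ref{conv}(a) it is not weakened. Infinite rate limits are known for mutually catalytic and symbiotic branching \cite{KM,BHO}, where a self-duality identifies the limit. We know of no duality for \eqref{MP}--\eqref{seg}. Two-type annihilation has also been studied without branching \cite{BL} and with supercritical branching \cite{AGJ,AAK}.

Here is the heuristic reason for the exponent $2$. A population which is present in a parabolic box of size $r$ typically has mass of order $r^2$ there. If both species are present, a fixed fraction of this mass is annihilated. The total mass is of order one, so there are about $r^{-2}$ such boxes.

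The same count shows why uniqueness is delicate. Changing the annihilation rule at scale $r$ moves a mass $r^2$ in each of $r^{-2}$ boxes, so the obvious error bound is of order one for every $r$. To do better, let $V(s,u)$ be a subsequential limit of the lattice semigroup applied to a test function. Undoing an annihilation at $x$ adds one small cluster of each sign, and its effect on $V$ is measured by
\begin{equation}\label{second}
V(s,u+\omega)+V(s,u-\omega)-2V(s,u),
\end{equation}
where $\omega$ is a small measure near $x$. If $x$ is far from both populations, \eqref{second} can be of order $\|\omega\|$. We prove that it is $o(\|\omega\|)$ if $u$ is non-degenerate at infinitely many scales around $x$, and that $K$-almost every point is of this kind. This resembles the smooth fit principle of singular control. It implies that $V(T-t,u_t)$ has constant mean for {\em every} segregated pair.

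Some of our tools have precedents. Restoring the killed mass (Lemma~\ref{ghost}) and the use of Tanaka-type identities (Proposition~\ref{local}) come from \cite{BEP}. Monotone couplings of annihilating systems appear in \cite{BL,AGJ}, and convexity in the initial condition is exploited in \cite{CFG,BBJJ}. A size-biased mass difference is followed across scales, for a different purpose, in \cite{LS}.

Section~\ref{prel} collects moment bounds and two couplings. In Section~\ref{secover} we show that overlap of the species forces annihilation. Section~\ref{seclim} gives existence and defines $V$. Theorem~\ref{dimthm} is proved in Section~\ref{secdim}. Section~\ref{secreg} describes the populations near a $K$-typical point. Theorems~\ref{unique} and \ref{conv} are proved in Section~\ref{secproofs}, apart from the estimate on \eqref{second}, which is deferred to Section~\ref{secfit}.

\paragraph{Convention on Constants.} The positive constants $C,c$ may change from line to line. They depend on $d$, $q$, and any parameters shown as subscripts or fixed in the argument at hand. We write $B_r=B(0,r)$, $Z=X+Y$, $u=X-Y$, $K(J,\psi)=\int_{J\times\R^d}\psi(x)K(dt,dx)$, and
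\[
\phi(y)=\exp\bigl(-\sqrt{1+|y|^2}\bigr),\qquad \phi_{x,R}(y)=\phi((y-x)/R).
\]

\section{Preliminaries}\label{prel}

Standard facts on super-Brownian motion can be found in \cite{Per}. Its canonical measure is denoted by $\N_x$, with generic path $(\omega_t)$. We have
\[
\N_x(\omega_t(f))=P_tf(x),\qquad \N_x(\|\omega_t\|^2)=t,\qquad \N_x(\omega_t\ne0)=2/t.
\]
A {\em free} pair $(\bar X,\bar Y)$ consists of two independent populations without annihilation.

Both classes in Definition~\ref{def} are preserved by isometries and by \eqref{scaling}. They are also preserved by conditioning on $\cF_t$ and shifting time by $t$. For \eqref{seg} this follows from Fatou's lemma.

In statements about the lattice system we often drop the index $n$, which may be any real number $\ge1$. There $dz$ means $n^{-d}$ times counting measure, and $p_t$, $P_t$ refer to the rescaled walk. The underlying motion is called $\xi$ in both settings. On the lattice $\|p_t\|_\infty=p_t(0)\le C(t^{-d/2}\wedge n^d)$, and $p_t\le C_A\phi$ for $t\in[1/A,5]$. The lattice system is dominated by a free pair of branching random walks, obtained by ignoring the annihilations.

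For an annihilating pair, bounded $f\ge0$ and $t<t_1$ (or $t\le t_1$ if $f$ is continuous), the mild form of \eqref{MP} reads
\begin{equation}\label{mild}
W_t:=X_t(P_{t_1-t}f)+\int_{(0,t]}\!\int P_{t_1-s}f\,dK=X_0(P_{t_1}f)+\int_0^t\!\!\int P_{t_1-s}f\,dM^X .
\end{equation}

\begin{lemma}\label{mom}
Let $\Gamma=\int_0^{t_1}\|P_sf\|_\infty ds$. For integers $k\ge2$,
\[
\E\sup_{t<t_1}W_t^k\le C_kW_0(W_0+\Gamma)^{k-1}.
\]
For the lattice system the same bound holds for $\E X_{t_1}(f)^k$, with $\Gamma+n^{-2}\|f\|_\infty$ in place of $\Gamma$.
\end{lemma}
\paragraph{Proof.} The continuous local martingale $W$ is non-negative, and $d\langle W\rangle_t\le\|P_{t_1-t}f\|_\infty W_t\,dt$. Use It\^o's formula, induction on $k$ and Doob's inequality. On the lattice it suffices to treat a free population. If $n^{-2}v_k(t,x)$ is the $k$th moment for one ancestor at $x$, then
\[
v_k(t)=n^{-2(k-1)}P_tf^k+\frac12\sum_{j=1}^{k-1}\binom kj\int_0^tP_{t-s}\bigl(v_j(s)v_{k-j}(s)\bigr)ds .
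\]
By induction $v_k(t)\le C_k(\Gamma+n^{-2}\|f\|_\infty)^{k-1}P_tf$. Now sum over the independent ancestors.\eop

In particular $W$ is a martingale, and $\E\|K\|\le\|X_0\|\wedge\|Y_0\|$.

\begin{lemma}\label{ghost}
Let $(X,Y,K)$ be an annihilating pair and $h>0$.

\noindent(a) Given the pair, let $J^+$ and $J^-$ be the sums of the atoms of two independent Poisson processes on $M_F\setminus\{0\}$, each with intensity
\[
\int_{(0,h)\times\R^d}\N_x(\omega_{h-t}\in\cdot)\,K(dt,dx).
\]
Then $(X_h+J^+,Y_h+J^-)$ has the law at time $h$ of the free pair started at $(X_0,Y_0)$. With probability one these two measures are singular to each other and to Lebesgue measure, and $K(\{h\}\times\R^d)=0$.

\noindent(b) If $Q\subset(0,h)\times\R^d$ is a bounded open set, then
\[
\Pe(X\text{ charges }Q)\le\int\N_y(\omega\text{ charges }Q)X_0(dy).
\]
\end{lemma}
\paragraph{Proof.} (a) Let $v,v'$ solve $\partial_tv=\frac12\Delta v-\frac12v^2$ with smooth bounded initial data $f,f'\ge0$. By It\^o's formula,
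\[
\exp\Bigl(-X_t(v_{h-t})-Y_t(v'_{h-t})-\int_{(0,t]}\!\int(v_{h-s}+v'_{h-s})\,dK\Bigr),\qquad t\le h,
\]
is a martingale. Taking means shows that $(X_{h-}+J^+,Y_{h-}+J^-)$ has the Laplace functional of $(\bar X_h,\bar Y_h)$. As $d\ge2$, $\bar Y_h$ is singular to Lebesgue measure. The independent measure $\bar X_h$ has an absolutely continuous mean, so $\bar X_h\perp\bar Y_h$. Finally $K(\{h\}\times\cdot)\le X_{h-}\wedge Y_{h-}=0$.

(b) Add to the equation for $v$ a smooth source $g\ge0$ with $\{g>0\}=Q$. The same argument gives
\[
\E e^{-\int X_s(g_s)ds}\ge\exp\Bigl(-\int\N_y\bigl(1-e^{-\int\omega_s(g_s)ds}\bigr)X_0(dy)\Bigr).
\]
Let $g\uparrow\infty$ on $Q$.\eop

We denote a lattice configuration by the signed measure $\zeta=X^n-Y^n$. The next coupling is designed for second differences.

\begin{lemma}\label{four}
Let $\zeta^1_0$ and $\beta_0,\beta'_0\ge0$ be lattice configurations. There is a Markov chain $(\zeta^1,\beta,\beta')$ with these initial values such that each of
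\[
\zeta^1,\qquad\zeta^2=\zeta^1+\beta,\qquad\zeta^3=\zeta^1+\beta',\qquad\zeta^4=\zeta^1+\beta+\beta'
\]
is a lattice system, and each of $\beta,\beta'$ is a free branching random walk.
\end{lemma}
\paragraph{Proof.} Consider compound particles of seven kinds, given by their contributions to $n^2(\zeta^1,\dots,\zeta^4)$:
\[
\begin{array}{lll}
e_\pm=\pm(1,1,1,1),&f_+=(0,1,0,1),&f_-=(-1,0,-1,0),\\
g=(-1,0,0,1),&f'_+=(0,0,1,1),&f'_-=(-1,-1,0,0).
\end{array}
\]
Let $(a_1,\dots,a_4)$ be the integer vector at a site, so that $a_1\le a_2,a_3\le a_4$ and $a_1+a_4=a_2+a_3$. It is a sum of compound particles with no cancellation in any coordinate:
\[
\begin{array}{ll}
a_1e_++(a_2-a_1)f_++(a_3-a_1)f'_+&\text{if }a_1\ge0,\\
|a_1|g+a_2f_++a_3f'_+&\text{if }a_1<0\le a_2,a_3,\\
(a_3-a_1)g+a_2f_++|a_3|f_-&\text{if }a_3<0\le a_2.
\end{array}
\]
The other cases follow by exchanging $a_2$ and $a_3$, or by the symmetry $(a_1,a_2,a_3,a_4)\mapsto-(a_4,a_3,a_2,a_1)$.

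Let each compound particle jump, die and split as a unit at the usual rates, and decompose again after each transition. As there is no cancellation, each $\zeta^i$ has the transition rates of the lattice system. Each of $f_\pm,g$ contributes one particle to $\beta$ and the other kinds contribute none, so $\beta$ is a free branching random walk. The same holds for $\beta'$, with $f'_\pm,g$.\eop

Let $\gamma$ be the mass distribution of the $g$-particles and $\nu$ that of the $f_\pm$- and $f'_\pm$-particles. Thus $\gamma$ is the part of $\beta$ and $\beta'$ which branches simultaneously in both, and
\begin{equation}\label{gammanu}
2\gamma=|\zeta^1|+|\zeta^4|-|\zeta^2|-|\zeta^3|,\qquad\nu=\beta+\beta'-2\gamma .
\end{equation}
Take $\beta'=0$ and compare two configurations with their minimum. This shows that
\begin{equation}\label{lip}
\zeta\mapsto\E_\zeta G(\zeta_t)\text{ is $1$-Lipschitz for $\|\cdot\|$ whenever $G$ is.}
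\end{equation}

\section{Overlap Forces Annihilation}\label{secover}

A mass $h$ spread over a distance $\sqrt h$ has density of order $\rho_h=h^{1-d/2}$. For a bounded Lipschitz function $\psi\ge0$, set
\begin{gather*}
\theta_h(a,b)=\frac{ab}{\rho_h+a+b},\qquad\psi^*_h(x)=E_x\sup_{s\le h}\psi(\xi_s),\\
\Theta_t(h,\psi)=\frac1h\int_0^h\!\!\int\psi(z)\,\theta_h\bigl(P_sX_t(z),P_sY_t(z)\bigr)\,dz\,ds .
\end{gather*}

\begin{proposition}\label{local}
Let $t,h>0$ and let $\psi$ be $\cF_t$-measurable. For a segregated pair, and for the lattice system if $h\ge n^{-2}$,
\[
\Theta_t(h,\psi)\le C\,\E\bigl[K((t,t+h],\psi_h^*)\mid\cF_t\bigr].
\]
For any annihilating pair, $\E\Theta_t(h,1)\le C\,\E K((t,t+h],1)+C_h\Lambda(t,t+h)$.
\end{proposition}
\paragraph{Proof.} Condition on $\cF_t$ and call this time $0$. Let $(X_t^\circ,Y_t^\circ)$ be $(X_t,Y_t)$ with $K(\{t\}\times\cdot)$ added to both components.

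Suppose $c_s(X,Y)$ is a polynomial in $(X,Y)$ with bounded continuous kernels. Let $F_t(X,Y)$ be the mean of $\int_t^hc_s(\bar X_s,\bar Y_s)ds$ for the free pair started from $(X,Y)$ at time $t$. It\^o's formula and Lemma~\ref{mom} give
\begin{equation}\label{loss}
F_0(X_0,Y_0)=\E\int_0^hc_s(X_s,Y_s)\,ds+\E(\text{loss}).
\end{equation}
The loss at a jump of $K$ is $F_t(X^\circ_t,Y^\circ_t)-F_t(X_t,Y_t)$. The remaining loss is the derivative of $F_t$ in the direction $(\delta_x,\delta_x)$, integrated against the continuous part of $K(dt,dx)$. We apply \eqref{loss} twice.

Take $\ve>0$ in the continuum and $\ve=0$ on the lattice, and put $g_s=1/(\rho_h+P_{s+\ve}Z_0)$. First let
\[
c_s(X,Y)=\iint p_\ve(x-y)\,\bigl[(\psi g_s)(x)\wedge(\psi g_s)(y)\bigr]X(dx)Y(dy).
\]
Then $F_t(X,Y)=\iint\kappa_t\,dX\,dY$ for a symmetric kernel $\kappa_t\ge0$. The loss is at most $\int(U^X+U^Y)\,dK$, where $U^Y_t(x)=\int\kappa_t(x,y)Y^\circ_t(dy)$ and $U^X$ is defined similarly.

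For the second application, start a motion $\xi$ from $x$ and an independent free population $\bar Y$ from $Y$, both at time $t$. Put
\[
L(ds)=g_s(\xi_s)P_\ve\bar Y_s(\xi_s)\,ds,\qquad H_t(x,Y)=\E\int_t^h\psi(\xi_s)L([s,h])\,L(ds).
\]
Since $(\int\psi(\xi_s)L(ds))^2\le2\sup_s\psi(\xi_s)\int\psi(\xi_s)L([s,h])L(ds)$, Cauchy--Schwarz gives
\begin{equation}\label{UH}
U^Y_t(x)^2\le2\psi^*_h(x)H_t(x,Y_t^\circ).
\end{equation}
By the Markov property, $X(H_t(\cdot,Y))$ is a functional $F_t$ as above, with $c_s\ge0$. It is increasing in $Y$. So \eqref{loss} gives
\begin{equation}\label{KH}
\E\int H_t(x,Y^\circ_t)K(dt,dx)\le X_0(H_0(\cdot,Y_0)).
\end{equation}

The right-hand side of \eqref{KH} equals
\[
\int_0^h\!\!\int(\psi g_s)(z)P_sX_0(z)\int_s^h\E\bigl[\bar Y_s(f_1)\bar Y_s(f_2)\bigr]\,ds'\,dz\,ds,
\]
where $f_1=p_\ve(z-\cdot)$ and $f_2=P_{s'-s+\ve}\bigl(p_{s'-s}(z-\cdot)g_{s'}\bigr)$. By the choice of $g$, $\E\bar Y_s(f_2)\le1$ and $\|P_rf_2\|_\infty\le\rho_h^{-1}p_{2(s'-s)+r}(0)$. The second moment formula therefore yields
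\[
\E\bigl[\bar Y_s(f_1)\bar Y_s(f_2)\bigr]\le P_{s+\ve}Y_0(z)\Bigl[1+\frac1{\rho_h}\int_0^hp_{2(s'-s)+r}(0)\,dr+\frac{p_{2(s'-s)}(0)}{n^2\rho_h}\Bigr].
\]
The last term is present only on the lattice. Since $d<4$ and $h\ge n^{-2}$, the integral of the bracket over $s'\in[s,h]$ is at most $Ch$.

Write $\Theta=\Theta_0(h,\psi)$ and, in the continuum, let $\ve\downarrow0$. By dominated convergence the upper limit of the right-hand side of \eqref{KH} is at most $Ch^2\Theta$. By Fatou's lemma the lower limit of the first $F_0$ is at least $h\Theta$. Combining \eqref{loss}, \eqref{UH}, \eqref{KH} and their analogues for $U^X$, we get
\[
h\Theta\le\liminf_{\ve\downarrow0}\E\int_0^hc_s(X_s,Y_s)ds+C\bigl(\E K((0,h],\psi^*_h)\bigr)^{1/2}(h^2\Theta)^{1/2},
\]
with the first choice of $c_s$. On the lattice the first term is zero, because the two types occupy different sites. In the continuum, undoing the conditioning, it is a.s.\ zero for a segregated pair, and for $\psi=1$ its mean is at most $\rho_h^{-1}\Lambda(t,t+h)$. Both claims follow.\eop

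Define the overlap and its low density part by
\[
O_t(h,\psi)=\int\psi\,(P_hX_t\wedge P_hY_t)\,dz,\qquad D_t(s,a)=\int P_sX_t\wedge P_sY_t\wedge a\,dz .
\]
The function $O_t(h)=O_t(h,1)$ increases with $h$, and tends to $0$ as $h\downarrow0$ if $X_t\perp Y_t$. We will use the elementary inequalities
\begin{align}
a\wedge b&\le3c^{-1}\theta_h(a,b)+a\wedge b\wedge c\rho_h&&(0<c\le1),\label{el1}\\
ab&\le2H\theta_h(a,b)+H^{-2}(a+b)^4&&(H\ge\rho_h).\label{el2}
\end{align}

\begin{corollary}\label{over}
Let $0<c\le1$.

\noindent(a) For any annihilating pair, and for the lattice system,
\[
\E\int_{(0,h]}\!\int P_{h-s}\psi\,dK\le O_0(h,\psi).
\]

\noindent(b) For any annihilating pair, $t\ge h$ and $s\in[h,3h]$,
\[
\E D_t(s,c\rho_h)\le C\sqrt c\,\E O_{t-h}(8h).
\]

\noindent(c) Let the pair be segregated and $t>0$. Let $\psi\le2$ be $\cF_t$-measurable, with $\psi^*_{2h}\le2\psi$ and $P_r\psi\ge\psi/2$ for $r\le h$. Then
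\[
O_t(h,\psi)\le\frac Cc\,\E\bigl[K((t,t+2h],\psi)\mid\cF_t\bigr]+\frac4h\int_h^{2h}D_t(s,c\rho_h)\,ds .
\]

\noindent(d) If the pair is segregated, then for $h\le1$ and $j\ge1$,
\[
\frac1h\int_0^T\E O_t(jh)\,dt+\sum_{0\le i\le T/h}\E O_{ih}(jh)\le C_{T,j}\,(\|X_0\|\wedge\|Y_0\|).
\]
\end{corollary}
\paragraph{Proof.} (a) By \eqref{mild}, the measure $f\mapsto\E\iint P_{h-s}f\,dK$ is dominated by $P_hX_0$ and by $P_hY_0$.

(b) By Lemma~\ref{ghost}(a), the cluster decomposition of the free process, and subadditivity,
\[
\E[P_sX_t(z)\wedge c\rho_h\mid\cF_{t-h}]\le\int\bigl(p_{s+h}(z-y)\wedge2ch^{-d/2}\bigr)X_{t-h}(dy)\le C\sqrt c\,P_{8h}X_{t-h}(z).
\]
In the last step we bounded the minimum by the geometric mean. The same holds for $Y$.

(c) For $s\in[h,2h]$ we have $O_t(h,\psi)\le2O_t(h,P_{s-h}\psi)\le2O_t(s,\psi)$. Average over $s$, and use \eqref{el1}, $\theta_h\le\theta_{2h}$ and Proposition~\ref{local}.

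(d) Let $m=\|X_0\|\wedge\|Y_0\|$ and $a(h)=h^{-1}\int_0^T\E O_t(h)dt$. By (b) and (c),
\[
a(h)\le Cm/c+C\sqrt c\,a(8h),
\]
and $a(h)\le Tm$ for $h\ge1$. Fixing $c$ small and iterating gives $a(h)\le C_Tm$ for all $h$. Jensen's inequality gives $\E O_t(jh)\le\E O_{t-r}((j+1)h)$ for $0\le r\le h\le t$. Averaging over $r$ bounds the sum.\eop

\begin{corollary}\label{latseg}
Suppose the lattice system satisfies $Z_0(\phi)\le\ell$, where $\ell\ge1$. For $A\ge1$ and $n^{-2}\le h\le1$,
\[
\frac1h\int_{h/2}^h\E\int_{1/A}^3\int_{B_{A+1}}P_sX_t(z)P_sY_t(z)\,dz\,dt\,ds\le C_A\ell^2h^{1/8}.
\]
\end{corollary}
\paragraph{Proof.} We have $\phi^*_h\le C\phi$ and $\E K((0,4],\phi)\le C\ell$. So Proposition~\ref{local} gives $\int_0^3\E\Theta_t(h,\phi)dt\le Ch\ell$. On the range of integration, Lemma~\ref{mom} applies with $W_0\le C_A\ell$ and $\Gamma+n^{-2}\|f\|_\infty\le Ch^{-1/2}$, so $\E(P_sZ_t(z))^4\le C_A\ell^4h^{-3/2}$. Use \eqref{el2} with $H=\ell h^{-7/8}$.\eop

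\section{Limit Points of the Approximating Systems}\label{seclim}

\begin{proposition}\label{tight}
Let $(X^n,Y^n,K^n)$ be lattice systems, or annihilating pairs with $\Lambda^n(\delta,T)\to0$ for all $0<\delta<T$. Assume the initial states converge to $(X_0,Y_0)\in\cM$. Then every subsequence has a further subsequence along which the conclusions of Theorem~\ref{conv} hold for some segregated pair starting at $(X_0,Y_0)$.
\end{proposition}
\paragraph{Proof.} The killing term cancels in $X^n_t+K^n_t$. So the usual proof for branching random walks \cite[Section II.4]{Per}, with the moment bounds of Lemma~\ref{mom}, shows that $X^n_\cdot+K^n_\cdot$ and $Y^n_\cdot+K^n_\cdot$ are tight with continuous limit points.

The masses $\|K^n\|$ are bounded in mean. First moments confine $K^n$ in space up to any time $T$. The probability that $K^n$ charges $(T,\infty)\times\R^d$ is at most the free survival probability, which is $O(1/T)$. So $K^n$ is tight.

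Let $(\hat X,\hat Y,K)$ be a limit point. Set $X_t=\hat X_t-K([0,t]\times\cdot)$, and similarly for $Y$. These measures are non-negative for a.e.\ $t$, hence for all $t$ by right continuity. In particular $K(\{0\}\times\cdot)\le X_0\wedge Y_0=0$. The martingale identities pass to the limit by uniform integrability, so $(X,Y,K)$ is an annihilating pair. By Lemma~\ref{ghost}(a), $K$ charges no fixed time. Hence the finite-dimensional distributions of $(X^n,Y^n)$ converge.

It remains to check \eqref{seg}. For fixed $h\le1$, Proposition~\ref{local} gives $\int_\delta^T\E\Theta^n_t(h,1)dt\le Ch+o(1)$. By Fatou's lemma, and the local limit theorem in the lattice case, $\int_\delta^T\E\Theta_t(h,1)dt\le Ch$. By Lemma~\ref{mom}, $\E\int(P_sZ_t)^4dz\le Ch^{-3/2}$ for $t\in[\delta,T]$ and $s\in[h/2,h]$. Now \eqref{el2} with $H=h^{-7/8}$ yields
\[
\frac1h\int_{h/2}^h\E\int_\delta^T\!\!\iint p_{2s}(x-y)X_t(dx)Y_t(dy)\,dt\,ds\le Ch^{1/8},
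\]
and \eqref{seg} follows.\eop

Any $(X_0,Y_0)\in\cM$ is a limit of lattice configurations. Indeed, approximate the two measures separately and cancel on each site. The cancelled mass tends to $0$ because $X_0\perp Y_0$. This proves the existence part of Theorem~\ref{unique}.

Fix $T>0$ and let $S$ be the set of positive dyadic multiples of $T$. Fix also
\begin{equation}\label{G}
G(u)=(1+\|f\|_\infty)^{-1}\cos(u(f)+a),\qquad f\in C_c^\infty,\ a\in\R,
\end{equation}
and put $V^n(s,\zeta)=\E_\zeta G(\zeta_s)$ for the lattice system.

\begin{lemma}\label{V}
There are a subsequence and continuous functions $V(s,\cdot)$ on $\cM$, $s\in S$, such that along this subsequence $V^n(s,\zeta^n)\to V(s,u)$ whenever $\zeta^n\to u$ in $\cM$. Each $V(s,\cdot)$ is $1$-Lipschitz for $\|\cdot\|$. Set $V(0,\cdot)=G$. For every $u\in\cM$ there is a segregated pair starting at $u$ for which
\begin{equation}\label{dpp}
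V(s+h,u)=\E V(s,u_h),\qquad s\in S\cup\{0\},\ h\in S.
\end{equation}
\end{lemma}
\paragraph{Proof.} We first show that $V^n(s,\zeta^n)-V^n(s,\tilde\zeta^n)\to0$ if $\zeta^n$ and $\tilde\zeta^n$ both tend to $u$ in $\cM$ along some subsequence.

Let $\delta<s$. Replace the lattice system by the dominating free pair during $[0,\delta]$, and cancel on each site at time $\delta$. By \eqref{lip} and Corollary~\ref{over}(a), this changes $V^n$ by at most $2\E\|K^n_\delta\|\le2\|P_\delta u^+\wedge P_\delta u^-\|+o(1)$. This is small when $\delta$ is small. So it is enough to couple the free populations started from $(\zeta^n)^\pm$ and $(\tilde\zeta^n)^\pm$ so that their mean total variation distance at time $\delta$ tends to $0$.

All but $o(1)$ of the initial mass can be matched in pairs of particles at distance $o(1)$. Give matched particles the same family tree. The walk is a sum of independent simple random walks along the directions $z$ in the support of $q$. The initial displacement of a matched pair is a combination of the vectors $z/n$ with integer coefficients $o(n)$. Along each line of descent, couple each of these simple random walks by reflection until the corresponding coefficient vanishes. This succeeds by time $\delta$ with probability $1-o(1)$, so the mean uncoupled mass is $o(1)$.

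Thus the functions $V^n(s,\cdot)$ are asymptotically equicontinuous at every point of the separable space $\cM$. A diagonal argument produces $V$. The Lipschitz bound follows from \eqref{lip}, by approximating the measures $u^\pm\wedge\tilde u^\pm$ and the four remainders separately. Finally, \eqref{dpp} follows from the Markov property of the lattice system, Proposition~\ref{tight}, and the fact that $(X_h,Y_h)\in\cM$ a.s.\eop

\section{Proof of Theorem~\ref{dimthm}}\label{secdim}

(a) By \cite[Theorem 3.3]{DIP}, the $\N_y$-measure of the clusters which leave $B(y,a)$ before time $3$ is at most $Ce^{-ca^2}$, for $a\ge1$. Hence there is a constant $j$ such that
\[
\N_y\bigl(\omega\text{ charges }(1,3)\times B_1\bigr)\le Cp_j(y).
\]
Let $Q_{t,z}=(t+r^2,t+3r^2)\times B(z,r)$. If $\cI$ meets $Q_{t,z}$ then both species charge it. Lemma~\ref{ghost}(b) and scaling give
\[
\Pe(\cI\cap Q_{t,z}\ne\emptyset\mid\cF_t)\le Cr^{d-2}\bigl(P_{jr^2}X_t(z)\wedge P_{jr^2}Y_t(z)\bigr).
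\]
By Corollary~\ref{over}(d),
\begin{equation}\label{vol}
\int_0^T\!\!\int\Pe(\cI\cap Q_{t,z}\ne\emptyset)\,dz\,dt\le C_Tr^d .
\end{equation}

A box $Q_{t,z}$ has volume $cr^{d+2}$. So for $3r^2<\delta$, the mean number of parabolic balls of radius $r$ needed to cover $\cI\cap([\delta,T]\times\R^d)$ is at most $C_Tr^{-2}$. Fatou's lemma bounds the mean $\mathcal H^2$-measure of this set uniformly in $\delta$. Both populations die out in finite time by Lemma~\ref{ghost}(a), so $\mathcal H^2(\cI)<\infty$ a.s.

Let $\cI_t$ be the section of $\cI$ at time $t$. The inner integral in \eqref{vol} is at least the mean volume of the $r$-neighbourhood of $\cI_{t+2r^2}$. Divide by $r^d$ and use Fatou's lemma to get $\int_0^T\E\,\#\cI_t\,dt<\infty$.

(b) If $X$ does not charge an open box, then testing \eqref{MP} against functions supported there shows that $K$ does not charge it either. The same holds for $Y$, so $K$ is supported by $\cI$.

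For dyadic $r$, cover $[\delta,T]\times\R^d$ by a grid of boxes $Q$ of duration $r^2$ and side $r$. If $Q$ has centre $z$ and ends at time $t_1$, then $K(Q)\le CW_{t_1}$, where $W$ is as in \eqref{mild} with $f=r^dp_{r^2}(z-\cdot)$. Here $W_0+\Gamma\le Cr^2\log(1/r)$, and the sum of $W_0$ over all boxes is at most $Cr^{-2}$. By Lemma~\ref{mom},
\[
\sum_Q\E K(Q)^k\le C_kr^{2k-4}\log^{k-1}(1/r).
\]
Given $\ve>0$, take $k>4/\ve$. By Borel--Cantelli, $K(Q)\le r^{2-\ve}$ for all these boxes once $r$ is small. The mass distribution principle shows that $K$ charges no Borel set of dimension less than $2$.

Finally, if $X_0,Y_0\neq0$, then by right continuity $\Theta_t(1,1)>0$ with positive probability for some $t>0$. Proposition~\ref{local} gives $\E\|K\|>0$.\eop

\section{Regular Points}\label{secreg}

\begin{definition}\label{good}
Let $(X,Y)\in M_F^2$, $x\in\R^d$ and $A\ge1$. A scale $R>0$ is {\em $A$-good at $x$} if there are $\ve\in[1/A,2]$ and $z$ with $|z-x|\le AR$ such that
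\[
R^d\,|P_{\ve R^2}(X-Y)(z)|>A^{-1}\bigl(R^2+(X+Y)(\phi_{x,R})\bigr).
\]
The point $x$ is {\em regular} for $(X,Y)$ if, for some $A$, infinitely many of the scales $2^{-j}$, $j\ge1$, are $A$-good at $x$.
\end{definition}

In this definition $P$ is the Brownian semigroup, even for lattice configurations. Goodness is an open condition on $(X,Y,x)$. It is preserved by \eqref{scaling} and by increasing $A$. The goal of this section is the following result.

\begin{proposition}\label{regular}
For a segregated pair, with probability one, $x$ is regular for $(X_{t-},Y_{t-})$ for $K$-a.e.\ $(t,x)$.
\end{proposition}

We first show that the two species cannot cancel each other in every local average, even at an exceptional time.

\begin{lemma}\label{nondeg}
For every $\eta\in(0,1)$ there is an $A$ with the following property. If $\ell\ge1$ and a segregated pair satisfies $Z_0(p_3)\le\ell$, then with probability at least $1-\eta$ there is no $t\in(1,2]$ such that
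\begin{equation}\label{badt}
Z_{t-}(B_{21})\ge\eta\ell\quad\text{and}\quad|P_\ve u_t(z)|\le\ell/A\ \text{ for all }\ve\in[1/A,2],\ z\in B_{25}.
\end{equation}
\end{lemma}
\paragraph{Proof.} By Lemma~\ref{mom}, $\sup_{t\le5/2}Z_t(p_{3-t})$ has $L^4$-norm at most $C\ell$. Take a smooth $\chi$ with $1_{B_{21}}\le\chi\le1_{B_{22}}$. By \eqref{MP}, the increments of the continuous process $Z_t(\chi)+2K_t(\chi)$ have fourth moments at most $C\ell^4|t-s|^2$. Kolmogorov's criterion gives $\delta_0(\eta)\le1/2$ such that, outside an event of probability $\eta/4$, any $t$ as in \eqref{badt} satisfies
\begin{equation}\label{before}
Z_s(B_{22})\ge\eta\ell/2\qquad\text{for all }s\in[t-\delta_0,t).
\end{equation}

\noindent{\bf Case 1.} $\ell\ge\ell_0$, where $\ell_0=\ell_0(\eta)$ is chosen below.

Here $u$ is close to a solution of the heat equation. Let $v_t=P_tu_0$. On $[1/2,5/2]\times B_{25}$ we have $|\partial_tv|\le C\ell$. Choose $\delta(\eta)\le\delta_0$ so that $\int_{B_{23}}|v_t-v_s|\,dz\le\eta\ell/16$ for such times with $|t-s|\le\delta$.

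Take a Lipschitz $\psi$ with $1_{B_{23}}\le\psi\le1_{B_{24}}$. For $h\le1/10$ and $t\le2+h$ we have $\psi^*_h\le Cp_{3-t}$. So Proposition~\ref{local} and \eqref{mild} give $\int_{1/2}^2\E\Theta_t(h,\psi)dt\le Ch\ell$. If $h=h(\eta)$ is small enough, there is therefore a non-random $\ve\in[h/2,h]$ such that, with probability at least $1-\eta/4$,
\begin{equation}\label{smalltheta}
3\int_{1/2}^2\int_{B_{23}}\theta_h(P_\ve X_s,P_\ve Y_s)\,dz\,ds\le\delta\eta\ell/32 .
\end{equation}
We may also assume that $P_\ve1_{B_{23}}\ge3/4$ on $B_{22}$.

Let $M=M^X-M^Y$ and
\[
N_t(z)=P_\ve u_t(z)-v_{t+\ve}(z)=\int_0^t\!\!\int p_{t-s+\ve}(z-y)M(ds,dy).
\]
Then $N_t(z)=M_t(p_\ve(z-\cdot))+\frac12\int_0^t\Delta N_s(z)ds$. For $z\in B_{23}$, the supremum over $t\le2$ of each term has second moment at most $C_h\ell$. So we can choose $\ell_0$ such that $\rho_h|B_{23}|\le\eta\ell/32$ and, with probability at least $1-\eta/4$,
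\[
\sup_{t\le2}\int_{B_{23}}|N_t|\,dz\le\eta\ell/16 .
\]

On these events, suppose $t$ satisfies \eqref{badt}. By \eqref{smalltheta} and \eqref{el1} with $c=1$, there is an $s\in[t-\delta,t)$ with $\int_{B_{23}}P_\ve X_s\wedge P_\ve Y_s\,dz\le\eta\ell/16$. By \eqref{before},
\[
\int_{B_{23}}|P_\ve u_s|\,dz\ge\tfrac38\eta\ell-\tfrac18\eta\ell=\tfrac14\eta\ell .
\]
The bounds on $v$ and $N$ now give $\int_{B_{23}}|P_\ve u_t|\,dz\ge\eta\ell/16$. This contradicts \eqref{badt} if $A$ is large.

\medskip
\noindent{\bf Case 2.} $\ell\le\ell_0$.

Here the noise keeps $u$ away from $0$. Let $\delta\le(\delta_0/2)\wedge(1/10)$, and let $Q_i$ be those cubes of a grid of mesh $\sqrt\delta$ which meet $B_{22}$. For $s\in\delta\Z\cap[1/2,2]$ and $t\in[s,s+2\delta]$, put
\[
f_{i,t}=P_{s+3\delta-t}1_{Q_i},\qquad U_t=\sum_iu_t(f_{i,t})^2 .
\]
We have $\sum_if_{i,t}\le1$, and $\sum_if_{i,t}^2\ge c_0$ on $B_{22}$ for a universal $c_0>0$. Lemma~\ref{mom} gives
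\[
\sum_{s,i}\E\sup_tZ_t(f_{i,t})^3\le C_{\ell_0}\,\delta\log^2(1/\delta).
\]
Fix $\delta$ so small that, with probability at least $1-\eta/4$, all the $Z_t(f_{i,t})$ are at most $c_0\eta/16$.

Each $u_t(f_{i,t})$ is a continuous martingale. So $U$ has drift $\mu_t=\sum_iZ_t(f_{i,t}^2)$, and by Jensen's inequality $d\langle U\rangle_t\le4U_t\max_iZ_t(f_{i,t})\,dt$. Let $T_s$ be the first time $t\ge s$ at which $Z_t(B_{22})<\eta/2$ or $\max_iZ_t(f_{i,t})>c_0\eta/16$, capped at $s+2\delta$. Before $T_s$ we have $\mu_t\ge c_0\eta/2$ and $d\langle U\rangle_t\le\frac12U_t\mu_t\,dt$.

Let $\kappa\in(0,1)$. By optional stopping, the probability that $T_s\ge s+\delta$ and $U<\kappa$ throughout $[s,s+\delta]$ is at most $2\kappa/(c_0\eta\delta)$. Once $U\ge\kappa$, the process $1/U$ is a local supermartingale up to $T_s$. So $U$ then falls to $\kappa^2$ by time $T_s$ with probability at most $\kappa$. Choose $\kappa$ so that these probabilities, summed over $s$, are at most $\eta/4$.

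Off all the exceptional events, suppose $t$ satisfies \eqref{badt}, and choose $s$ with $t\in(s+\delta,s+2\delta]$. Then $T_s\ge t$ by \eqref{before}, so $U_t>\kappa^2$. But \eqref{badt} gives $U_t\le C\ell_0^2/A^2$ if $A\ge1/\delta$. This is a contradiction for large $A$.\eop

Write $M_R(t,x)=Z_{t-}(\phi_{x,R})$, which increases with $R$. Let $\mathcal E(R,A)$ be the set of $(t,x)$ such that $M_{2R}\le2^8M_R$ but $R$ is not $A$-good at $x$ for $(X_{t-},Y_{t-})$.

\begin{lemma}\label{box}
Let $Q=(1,2]\times B_1$. There are $C,c_1>0$ such that for every $\eta\in(0,1)$ there is an $A$ for which every segregated pair satisfies
\[
\E K\bigl(Q\cap(\{M_1<c_1\eta\}\cup\mathcal E(1,A))\bigr)\le C(\eta w+w\wedge\eta),\qquad w=X_0(p_3)\wedge Y_0(p_3).
\]
\end{lemma}
\paragraph{Proof.} For $t\le2$ let $a_t=X_t(p_{3-t})$, $b_t=Y_t(p_{3-t})$ and $w_t=a_t\wedge b_t$. By \eqref{mild}, $w_t+\int_{(0,t]}\int p_{3-s}\,dK$ is the minimum of two continuous martingales, hence a supermartingale. The Meyer--It\^o formula for the concave function $y\mapsto y\wedge\eta(1+w)$ gives
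\begin{equation}\label{lowlevel}
\E K\bigl(Q\cap\{w_{t-}\le\eta(1+w)\}\bigr)\le C\bigl(w\wedge\eta(1+w)\bigr)\le C(\eta w+w\wedge\eta).
\end{equation}
On $Q$ we have $M_1\ge c_1w_{t-}$ for some $c_1>0$, so this takes care of $\{M_1<c_1\eta\}$.

If $w<\eta$, the bound $\E K(Q)\le Cw$ finishes the proof. If $w\ge\eta$, Lemma~\ref{mom} gives $\E K(Q)^2\le Cw^2/\eta$. By Cauchy--Schwarz and \eqref{lowlevel}, it then suffices to show that for large $A$,
\begin{equation}\label{eta3}
\Pe\bigl(w_{t-}>\eta(1+w)\text{ for some }(t,x)\in Q\cap\mathcal E(1,A)\bigr)\le\eta^3 .
\end{equation}

By the maximal inequalities there is an $H=H(\eta)\ge1$ such that, outside an event of probability $\eta^3/2$,
\[
\sup_{t\le2}w_t\le H(1+w),\qquad\sup_{t\le2}|(a_t-b_t)-(a_0-b_0)|\le H\sqrt{a_0+b_0}.
\]
Assume this, and let $(t,x)$ be as in \eqref{eta3}. For $|y|\ge20$ we have $\phi(y)\le e^{-9}\phi(y/2)$. So $M_2\le2^8M_1$ implies
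\[
Z_{t-}(B_{21})\ge M_1/2,\qquad\text{and hence}\qquad M_1\le C(a_{t-}+b_{t-}).
\]
Since scale $1$ is not $A$-good, $|a_{t-}-b_{t-}|\le(1+M_1)/A$. For large $A$ it follows that $a_{t-}+b_{t-}\le4w_{t-}+1\le5H(1+w)$. Therefore
\[
a_0+b_0=2w+|a_0-b_0|\le7H(1+w)+H\sqrt{a_0+b_0}.
\]
Thus $a_0+b_0$ and $1+M_1$ are both at most $\ell=H'(1+w)$, where $H'$ depends only on $\eta$.

If $a_0+b_0>\ell$, no such $(t,x)$ exists and \eqref{eta3} holds. Otherwise, note that $Z_{t-}(B_{21})\ge c_1\eta\ell/(2H')$. Also, if $A\ge26$, then $|P_\ve u_t|\le\ell/A$ on $B_{25}$ for all $\ve\in[1/A,2]$. Lemma~\ref{nondeg}, with $(c_1\eta/(2H'))\wedge(\eta^3/2)$ in place of $\eta$, gives \eqref{eta3}.\eop

\paragraph{Proof of Proposition~\ref{regular}.} Condition on $\cF_{iR^2}$, translate by $x_0$, rescale by $R$ and apply Lemma~\ref{box}. Integrating in $x_0$ and summing over $1\le i\le T/R^2$, we obtain
\begin{multline*}
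\E K\bigl(\{2R^2<t\le T\}\cap(\{M_R<c_1\eta R^2\}\cup\mathcal E(R,A))\bigr)\\
\le C\sum_i\E\bigl[\eta\,O_{iR^2}(3R^2)+D_{iR^2}(3R^2,\eta\rho_{R^2})\bigr]\le C_T\sqrt\eta ,
\end{multline*}
by Corollary~\ref{over}(b,d). Here $A=A(\eta)$ does not depend on $R\le1$.

Fix $t_0>0$, and let $\mu$ be the finite measure $\Pe(d\varpi)K(\varpi;dt,dx)$ restricted to $t\in[t_0,T]$. Let $J$ be large. By the last display and Markov's inequality, outside a set of $\mu$-measure $C_T\sqrt\eta+o(1)$ the following hold:
\[
M_{2^{-2J}}\ge c_1\eta2^{-4J},\qquad\|Z_{t-}\|\le J,\qquad\#\{j\in(J,2J]:(t,x)\in\mathcal E(2^{-j},A)\}\le J/4 .
\]
The first two imply that $M_{2^{1-j}}>2^8M_{2^{-j}}$ for at most $J/2+O(\log J)$ values of $j\in(J,2J]$. So some $2^{-j}$ with $j\in(J,2J]$ is $A$-good. Letting $J\to\infty$, we see that infinitely many scales are $A$-good outside a set of $\mu$-measure $C_T\sqrt\eta$. Since $\eta$, $t_0$ and $T$ are arbitrary, we are done.\eop

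\section{Remaining Proofs of Main Results}\label{secproofs}

Let $G$, $S$ and $V$ be as in Lemma~\ref{V}. The next proposition is the smooth fit estimate. Its proof is given in Section~\ref{secfit}.

\begin{proposition}\label{fit}
For all $A\ge1$ and $\eta>0$ there are an integer $k$ and $\tau\in(0,1)$ with the following property. Suppose the scales $R_1,\dots,R_k$ satisfy $R_{j+1}\le\tau R_j$ and are $A$-good at $x$ for $u\in\cM$. Suppose $\omega\in M_F$ is singular to $|u|$ and
\begin{equation}\label{smallomega}
\|\omega\|<\tau R_k^2,\qquad\int\bigl(1\wedge|y-x|^2R_k^{-2}\bigr)\,\omega(dy)<\tau\|\omega\| .
\end{equation}
Then for all $s\in S$ with $s\ge4R_1^2$,
\[
|V(s,u+\omega)+V(s,u-\omega)-2V(s,u)|\le\eta\|\omega\| .
\]
\end{proposition}

Fix $\eta\in(0,1)$, $A\ge1$ and a finite set $\cR$ of dyadic scales. Let $k,\tau$ be given by Proposition~\ref{fit} for $(2A,\eta)$. For $(X,Y)\in M_F^2$, let $\cO(X,Y)$ be the set of $x$ at which $\cR$ contains $k$ scales which are $A$-good and satisfy $R_{j+1}\le\tau R_j$.

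Let $\|\cdot\|_-$ be the norm of the Sobolev space $H^{-4}(\R^d)$. For scales in $\cR$, the test functions in Definition~\ref{good} are bounded in $H^4$. So there is a $\delta=\delta(A,\cR)>0$ with the following property. Suppose $\text{dist}(x,\cO(X,Y))<\delta$, and $u'\in\cM$, $Z'\in M_F$ satisfy
\begin{equation}\label{near}
|u'|\le Z',\qquad\|u'-(X-Y)\|_-\le\delta,\qquad\|Z'-(X+Y)\|_-\le\delta .
\end{equation}
Then $\cR$ contains $k$ such separated scales which are $2A$-good at $x$ for $u'$. Define
\[
\psi_{X,Y}(x)=\eta+\bigl(1\wedge\delta^{-1}\text{dist}(x,\cO(X,Y))\bigr).
\]
This function takes values in $[\eta,2]$ and is $\delta^{-1}$-Lipschitz in $x$. Since goodness is an open condition, it is upper semicontinuous in $(X,Y)$.

\begin{lemma}\label{step}
There are $h_0,C>0$, depending on $\eta,A,\cR$, such that every annihilating pair satisfies
\[
\bigl|\E V(s,u_h)-\E V(s,\bar X_h-\bar Y_h)\bigr|\le3\,\E K((0,h],\psi_{X_0,Y_0})+Ch^2(1+\|Z_0\|)^5
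\]
for $h\le h_0$ and $s\in S$ with $s\ge4(\max\cR)^2$. Here the free pair also starts at $(X_0,Y_0)$.
\end{lemma}
\paragraph{Proof.} Realize $\bar X_h=X_h+J^+$ and $\bar Y_h=Y_h+J^-$ as in Lemma~\ref{ghost}. Give the Poisson atoms independent uniform marks in $[0,1]$. Let $J^\pm_\vartheta$ be the sum of the atoms with marks at most $\vartheta$, and put $u^\vartheta=u_h+J^+_\vartheta-J^-_\vartheta$. The perturbation formula for Poisson processes \cite[Chapter 19]{LP} gives
\begin{multline}\label{mecke}
\E V(s,u^1)-\E V(s,u^0)=\int_0^1d\vartheta\;\E\int_{(0,h)\times\R^d}K(dt,dx)\\
\times\N_x\bigl[V(s,u^\vartheta+\omega_{h-t})+V(s,u^\vartheta-\omega_{h-t})-2V(s,u^\vartheta)\bigr].
\end{multline}
The formula extends from finite to infinite intensity because $V$ is Lipschitz and $\N_x\|\omega_r\|=1$.

The bracket is always at most $2\|\omega_{h-t}\|$ in absolute value. The measure $|u^\vartheta|\le\bar X_h+\bar Y_h$ is singular to Lebesgue measure, and hence to $\omega_{h-t}$, $\N_x$-a.e. So by Proposition~\ref{fit}, the bracket is at most $\eta\|\omega_{h-t}\|$ unless one of the following occurs.

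(i) $\text{dist}(x,\cO(X_0,Y_0))\ge\delta$. In this case $\psi_{X_0,Y_0}(x)\ge1$.

(ii) $\omega_{h-t}$ violates \eqref{smallomega} with $\min\cR$ in place of $R_k$. We have $\N_x\|\omega_r\|^2=r$ and $\N_x\,\omega_r(|\cdot-x|^2)=d\,r$. So the $\N_x$-integral of $\|\omega_{h-t}\|$ over this event is at most $Ch$.

(iii) \eqref{near} fails for $u'=u^\vartheta$, $Z'=\bar X_h+\bar Y_h$ and $(X,Y)=(X_0,Y_0)$. The maps $y\mapsto\delta_y$ and $y\mapsto\Delta\delta_y$ are bounded into $H^{-4}$. By \eqref{MP} and Burkholder's inequality in this Hilbert space, the eighth moments of
\[
\|u_h-u_0\|_-,\qquad\|\bar X_h-X_0\|_-,\qquad\|\bar Y_h-Y_0\|_-
\]
are at most $Ch^4(1+\|Z_0\|)^8$. The same bound follows for $J^+-J^-$. It also holds for $J^+_\vartheta-J^-_\vartheta$, which is a conditional expectation of $J^+-J^-$. By Markov's inequality and Cauchy--Schwarz, (iii) contributes at most $Ch^2(1+\|Z_0\|)^5$ to \eqref{mecke}.

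The main case and (i) contribute at most $2\E K((0,h],\psi_{X_0,Y_0})$. Since $\psi\ge\eta$, (ii) contributes at most $\E K((0,h],\psi_{X_0,Y_0})$ for small $h$.\eop

\noindent{\bf Proof of Theorem~\ref{unique}.} Existence was proved in Section~\ref{seclim}, and $(X_t,Y_t)\in\cM$ a.s.\ by Lemma~\ref{ghost}. Let $(X,Y,K)$ be any segregated pair starting at $u_0\in\cM$. We claim that
\begin{equation}\label{claim}
\E G(u_T)=V(T,u_0).
\end{equation}

Fix $s_0\in S$ with $s_0<T$, and $\eta\in(0,1)$. By Proposition~\ref{regular} we can choose first $A$, and then $\cR$ with $4(\max\cR)^2\le s_0$, so that
\[
\E K\bigl(\{(t,x):t\le T,\ x\notin\cO(X_{t-},Y_{t-})\}\bigr)\le\eta .
\]
Let $h=2^{-j}T$, $t_i=ih$ and $\psi_i=\psi_{X_{t_i},Y_{t_i}}$. The sums below are over $i\ge0$ with $t_{i+1}\le T-s_0$. If $t\in(t_i,t_{i+2}]$ and $h\to0$, then $(X_{t_i},Y_{t_i})\to(X_{t-},Y_{t-})$. Upper semicontinuity and Fatou's lemma therefore give
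\begin{equation}\label{sumK}
\limsup_{h\to0}\sum_i\E K((t_i,t_{i+2}],\psi_i)\le2\,\E\int_{(0,T]}\!\int\psi_{X_{t-},Y_{t-}}(x)\,K(dt,dx)\le2\eta(1+\|u_0\|).
\end{equation}

Put
\[
\Delta_i=\E\bigl[V(T-t_{i+1},u_{t_{i+1}})\mid\cF_{t_i}\bigr]-V(T-t_i,u_{t_i}).
\]
We apply Lemma~\ref{step} to two pairs starting at $u_{t_i}$. The first is our pair, conditioned on $\cF_{t_i}$. The second is the pair in \eqref{dpp}. The free term is the same for both. For small $h$ the functions $\psi_i$ satisfy the hypotheses of Corollary~\ref{over}(c), and the killing of the second pair is bounded by Corollary~\ref{over}(a). We get
\[
|\Delta_i|\le3\,\E\bigl[K((t_i,t_{i+1}],\psi_i)\mid\cF_{t_i}\bigr]+6\,O_{t_i}(h,\psi_i)+Ch^2(1+\|Z_{t_i}\|)^5 .
\]

The last terms have total mean $O(h)$. Also $O_0(h,\psi_0)\to0$, because $X_0\perp Y_0$. For $i\ge1$, bound $O_{t_i}(h,\psi_i)$ by Corollary~\ref{over}(c), and sum the $D$-terms using parts (b) and (d). Together with \eqref{sumK}, this gives for every $c\in(0,1]$,
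\[
|\E V(s_0,u_{T-s_0})-V(T,u_0)|\le\limsup_{h\to0}\sum_i\E|\Delta_i|\le C(\eta/c+\sqrt c).
\]
The constant here depends only on $T$ and $\|u_0\|$. Let $\eta\downarrow0$ and then $c\downarrow0$ to see that the left-hand side is zero. By \eqref{dpp} and \eqref{MP}, $|V(s_0,u)-G(u)|\le C\sqrt{s_0}(1+\|u\|)$. Since $t\mapsto u_t(f)$ is continuous, letting $s_0\downarrow0$ proves \eqref{claim}.

The right-hand side of \eqref{claim} does not depend on the pair. As $f$, $a$ and $T$ were arbitrary, the law of $u_T$ is determined by $u_0$, and so is that of $(X_T,Y_T)=(u_T^+,u_T^-)$. Applying this to the conditional law given $\cF_t$ shows that $(X,Y)$ is $(\cF_t)$-Markov, with a transition function which does not depend on the pair. Hence the law of $(X,Y)$ is unique.

By this Markov property, every martingale for the filtration generated by $(X,Y)$ is an $(\cF_t)$-martingale. So the continuous martingale part $M^X(f)$ of the semimartingale $X(f)$ is the same in both filtrations. Then \eqref{MP} expresses $K$ as a functional of $(X,Y)$ which depends only on their law, and the law of $(X,Y,K)$ is unique. Covariance follows, since isometries and scalings map segregated pairs to segregated pairs.\eop

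\noindent{\bf Proof of Theorem~\ref{conv}.} Part (a) follows from Proposition~\ref{tight} and Theorem~\ref{unique}. For (b), it remains to check that $\Lambda^n(\delta,T)\to0$.

By the definition of collision local time, the integral in \eqref{seg} converges in probability, as $\ve\downarrow0$, to $L(X^n,Y^n)((\delta,T]\times\R^d)$. The pair is dominated by two independent super-Brownian motions \cite[Theorem 5.1]{BEP}. For these, the second moment formula shows that the same integrals are bounded in $L^2$, uniformly in $\ve$ (see \cite[Section 5]{BEP}). So the convergence also holds in $L^1$, and
\[
\Lambda^n(\delta,T)\le\lambda_n^{-1}\E\|K^n\|\le\lambda_n^{-1}\|X_0^n\|\to0 .
\]
This completes the proof.\eop

\section{Proof of Proposition~\ref{fit}}\label{secfit}

We work with the coupling of Lemma~\ref{four}, started from
\begin{equation}\label{start}
(\zeta_0^1,\zeta_0^2,\zeta_0^3,\zeta_0^4)=(\zeta-\omega,\ \zeta,\ \zeta,\ \zeta+\omega).
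\end{equation}
Initially $\beta=\beta'=\gamma=\omega$. The second difference of $V^n$ is bounded by the smaller of the two populations $\beta$ and $\beta'$, so we want to show that they rarely both survive. This fails as long as they consist of the same $g$-particles. The first lemma shows that at a good scale, the surrounding populations break up a fixed fraction of the $g$-particles.

Let $m_t(\zeta)=\E_\zeta\|\zeta_t\|$, which is $1$-Lipschitz by \eqref{lip}. For any initial state of the coupling, \eqref{gammanu} gives
\begin{equation}\label{mformula}
2\,\E\|\gamma_t\|=m_t(\zeta^1_0)+m_t(\zeta^4_0)-m_t(\zeta^2_0)-m_t(\zeta^3_0),\qquad\E\|\nu_t\|=\|\beta_0\|+\|\beta_0'\|-2\,\E\|\gamma_t\| .
\end{equation}

\begin{lemma}\label{convert}
For $A\ge1$ there are $c_A>0$ and $n_A$ such that the following holds for $n\ge n_A$. Suppose scale $1$ is $A$-good at $x$ for $\zeta$, $0<\|\omega\|\le1$, and $\omega(B(x,1))\ge\|\omega\|/2$. Then the coupling started from \eqref{start} satisfies
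\[
\int_0^3\E\|\nu_t\|\,dt\ge c_A\|\omega\| .
\]
\end{lemma}
\paragraph{Proof.} Translate space so that $x=0$, and put $\ell=1+|\zeta|(\phi)$. By \eqref{mformula}, the sequence $j\mapsto m_t(\zeta+j\omega)$, $j\in\Z$, is convex. So replacing $\omega$ by $j\omega$ can only increase $\E\|\gamma_t\|/\|\omega\|$, and can only decrease $\E\|\nu_t\|/\|\omega\|$. We may therefore assume instead that $\ell\le\|\omega\|\le2\ell$, and we must bound $\Upsilon=\int_0^3\E\|\nu_t\|dt$ below by $c_A\ell$.

Let $(\ve,z_0)$ be as in Definition~\ref{good}. Near this point, the Brownian density $p_t(z-\cdot)$ and its first derivatives in $(t,z)$ are bounded by $C_A\phi$. By the local limit theorem and the exponential tail bounds for the walk, the lattice density differs from it by $o(1)\phi$. So there are $a=a(A)\in(0,1/2)$ and a sign $\iota$ such that for large $n$, with $P$ now the lattice semigroup,
\[
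\iota P_t\zeta(z)\ge\frac\ell{2A},\qquad P_t\omega(z)\ge c_A\ell\qquad\text{for }t\in[\ve,\ve+2a],\ z\in B(z_0,a).
\]

Let $h\le a$, and write $\langle\cdot\rangle$ for the average over $s\in[h/2,h]$, $t\in[\ve,\ve+a]$ and $z\in B(z_0,a)$. Annihilation does not change the signed measure. So the means of $P_s\zeta^2_t(z)$ and $P_s\beta_t(z)$ are $P_{t+s}\zeta(z)$ and $P_{t+s}\omega(z)$. Only transitions of $f_+$-particles change both $\zeta^2$ and $\beta$, so the covariance of these two variables is at most $C_h\Upsilon$ in absolute value. Hence
\begin{equation}\label{lower}
\bigl\langle\E\,|P_s\zeta_t^2|\,P_s\beta_t\bigr\rangle\ge c_A\ell^2-C_h\Upsilon .
\end{equation}

For an upper bound, let $\pi^\pm$ be the mass distributions of the $e_\pm$-particles. From the list of compound particles,
\begin{gather*}
\pi^++\pi^-\le|\zeta^2|\le\pi^++\pi^-+\nu,\qquad\beta\le\gamma+\nu,\\
\pi^+=(\zeta^1)^+,\qquad\gamma\le(\zeta^1)^-,\qquad\pi^-=(\zeta^4)^-,\qquad\gamma\le(\zeta^4)^+ .
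\end{gather*}
Therefore
\[
|P_s\zeta^2_t|\,P_s\beta_t\le\sum_{i=1,4}P_s(\zeta^i_t)^+\,P_s(\zeta^i_t)^-+C_h\|\nu_t\|\bigl(P_s|\zeta^2_t|+P_s\beta_t\bigr).
\]
Corollary~\ref{latseg} applies to $\zeta^1$ and $\zeta^4$, with $3\ell$ in place of $\ell$. By Lemma~\ref{mom}, each of $\|\nu_t\|$, $P_s|\zeta_t^2|(z)$ and $P_s\beta_t(z)$ has $L^3$-norm at most $C_{A,h}\ell$. Apply Cauchy--Schwarz to the last term and combine with \eqref{lower}. Since $\Upsilon\le12\ell$, we obtain
\[
c_A\ell^2\le C_A\ell^2h^{1/8}+C_{A,h}\,\ell^{3/2}\Upsilon^{1/2}.
\]
Choosing $h=h(A)$ small gives $\Upsilon\ge c_A\ell$.\eop

Put $b=\|\beta\|$, $b'=\|\beta'\|$, $\sigma=b+b'$, and
\begin{equation}\label{Phi}
\Phi=\frac{bb'}\sigma=\frac\sigma4-\frac{(b-b')^2}{4\sigma}\qquad(\Phi=0\text{ if }\sigma=0).
\end{equation}
The masses $b$ and $b'$ are martingales, with $d\langle b-b'\rangle_t=\|\nu_t\|dt$ and $d\langle\sigma\rangle_t\le2\sigma_tdt$.

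As $\Phi$ is concave in $(b,b')$, the branching of $g$-particles gives it a non-positive drift. Since $\Phi=b'-b'^2/\sigma$, each $f_\pm$-particle contributes a drift of at most $-n^{-2}b'^2/\sigma^3$. Similarly each $f'_\pm$-particle contributes at most $-n^{-2}b^2/\sigma^3$. So $\Phi$ is a supermartingale with
\begin{equation}\label{drift}
\text{drift}\le-\|\nu_t\|\,(b_t\wedge b'_t)^2\,\sigma_t^{-3}.
\end{equation}
The function $e(t)=\E\Phi_t/\sigma_0$ is therefore non-increasing, with values in $[0,1/4]$.

\begin{lemma}\label{decay}
For $A\ge1$ and $\eta\in(0,1)$ there are $\tau\in(0,1/8]$, $c>0$ and $n_0$ such that the following holds. Suppose $R$ is $A$-good at $x$ for $\zeta$, $nR\ge n_0$, and $\omega$ satisfies \eqref{smallomega} with $R$ in place of $R_k$. If the coupling starts from \eqref{start} and $e(4R^2)>2\eta$, then
\[
e(\tau R^2/2)-e(4R^2)\ge c .
\]
\end{lemma}
\paragraph{Proof.} By scaling and translation take $R=1$ and $x=0$. Let $\Q$ be the law with density $\sigma_t/\sigma_0$ on $\cF_t$. Then $e(t)=\Q(\Phi_t/\sigma_t)$, and $\Phi\le b\wedge b'$. So for $t\le\tau$,
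\begin{equation}\label{balanced}
\Q(b_t\wedge b_t'\ge\eta\sigma_t)\ge\eta .
\end{equation}

We first check that little else happens before time $\tau$. For $t\le\tau$, \eqref{smallomega} gives
\[
\Q(\sigma_t)\le\sigma_0+2t\le4\tau,\qquad\Q\bigl((\beta_t+\beta'_t)(B_1^c)/\sigma_t\bigr)=\omega(P_t1_{B_1^c})/\|\omega\|\le C\tau .
\]
Consider a compound particle which contributes $jn^{-2}$ to $\sigma$. Under $\Q$ its rates of splitting and of death are multiplied by $1+jn^{-2}/\sigma$ and $1-jn^{-2}/\sigma$, respectively. Summing over all particles, the drifts of $\zeta^2(f)$ and $|\zeta^2|(f)$ change by at most $\|f\|_\infty$. The total branching rates and the jump rates are unchanged.

Let $\ell=1+|\zeta|(\phi)$, and let $f$ be the Gaussian kernel which witnesses goodness in Definition~\ref{good}. The functions $f$, $\phi$ and their first two derivatives are bounded by $C_A\phi$. Gronwall's lemma gives $\Q(|\zeta^2_t|(\phi))\le C\ell$ for $t\le1$. The drifts and quadratic variations then yield
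\[
\Q\bigl(|\zeta^2_t(f)-\zeta(f)|\bigr)+\Q\bigl((|\zeta^2_t|(\phi)-|\zeta|(\phi))^+\bigr)\le C_A\ell\sqrt t .
\]

By these estimates and \eqref{balanced}, we can fix $\tau=\tau(A,\eta)$ so that for each $t\le\tau$, the following event $\mathcal A_t$ has $\Q$-probability at least $\eta/2$:
\[
\text{scale $1$ is $2A$-good at $0$ for $\zeta^2_t$},\qquad\sigma_t\le1,\qquad(\beta_t+\beta_t')(B_1^c)\le\sigma_t/8,\qquad b_t\wedge b_t'\ge\eta\sigma_t .
\]
For a constant $\kappa=\kappa(A)\le1/2$ chosen below, put $\mathcal A'_t=\mathcal A_t\cap\{\|\nu_t\|\le\kappa\sigma_t\}$.

\medskip
\noindent{\bf Case 1.} $\Q(\mathcal A'_t)<\eta/4$ for all $t\in[\tau/2,\tau]$.

On $\mathcal A_t\setminus\mathcal A'_t$ the drift \eqref{drift} is at most $-\kappa\eta^2\le-\kappa\eta^2\sigma_t$. This event has $\Q$-probability at least $\eta/4$. Hence $e(\tau/2)-e(\tau)\ge\kappa\eta^3\tau/8$.

\medskip
\noindent{\bf Case 2.} $\Q(\mathcal A'_t)\ge\eta/4$ for some $t\in[\tau/2,\tau]$.

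Work on $\mathcal A_t'$. There $\|\gamma_t\|\ge\sigma_t/4$ and $\gamma_t(B_1^c)\le\sigma_t/16$. So Lemma~\ref{convert} applies, with $2A$, to the starting point
\[
(\zeta^2_t-\gamma_t,\ \zeta^2_t,\ \zeta^2_t,\ \zeta^2_t+\gamma_t).
\]
The distances of its four components from $(\zeta^1_t,\dots,\zeta_t^4)$ sum to at most $2\|\nu_t\|$. By \eqref{mformula} and the Lipschitz property of $m_r$,
\[
\E\bigl[(b_{t+3}-b'_{t+3})^2\mid\cF_t\bigr]\ge\int_0^3\E\bigl[\|\nu_{t+r}\|\mid\cF_t\bigr]dr\ge c_{2A}\|\gamma_t\|-3\|\nu_t\|\ge c_{2A}\sigma_t/8,
\]
provided $\kappa\le c_{2A}/24$. Since $\sigma_t\le1$, Lemma~\ref{mom} gives $\E[\sigma_{t+3}^3\mid\cF_t]\le C\sigma_t$. By Cauchy--Schwarz,
\[
\E\Bigl[\frac{(b_{t+3}-b'_{t+3})^2}{\sigma_{t+3}}\Bigm|\cF_t\Bigr]\ge\frac{(c_{2A}\sigma_t/8)^2}{C\sigma_t}=:c'\sigma_t .
\]
At time $t$ the same ratio is at most $\kappa^2\sigma_t$. Take $\kappa^2\le c'/2$. Then \eqref{Phi} gives $\Phi_t-\E[\Phi_{t+3}\mid\cF_t]\ge c'\sigma_t/8$ on $\mathcal A'_t$. Off $\mathcal A'_t$ this difference is non-negative. Hence $e(t)-e(t+3)\ge c'\eta/32$.\eop

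\paragraph{Proof of Proposition~\ref{fit}.} Let $\tau$ and $c$ be given by Lemma~\ref{decay} for $(A,\eta/16)$, and take $k>1/c$. Choose lattice configurations $\zeta^n\to u$ in $\cM$ and $0\le\omega^n\to\omega$. Since $\omega\perp|u|$, we have $\zeta^n\pm\omega^n\to u\pm\omega$ in $\cM$. The hypotheses are open conditions. So for large $n$, Lemma~\ref{decay} applies to $(\zeta^n,\omega^n)$ at each of the scales $R_1,\dots,R_k$.

The intervals $(\tau R_j^2/2,4R_j^2)$ are disjoint. If $e(4R_1^2)>\eta/8$, then $e$ would decrease by at least $c$ on each of them, which is impossible. So $e(s)\le\eta/8$ for $s\ge4R_1^2$. Since $G$ is $1$-Lipschitz and $b\wedge b'\le2\Phi$,
\begin{align*}
|V^n(s,\zeta^n+\omega^n)&+V^n(s,\zeta^n-\omega^n)-2V^n(s,\zeta^n)|\\
&\le\E\bigl|G(\zeta^4_s)-G(\zeta^3_s)-G(\zeta^2_s)+G(\zeta^1_s)\bigr|\\
&\le2\,\E(b_s\wedge b_s')\le4\sigma_0\,e(s)\le\eta\|\omega^n\| .
\end{align*}
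Let $n\to\infty$ along the subsequence of Lemma~\ref{V}.\eop

\end{document}
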